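\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\Orb}{{\mathcal Z}}
\newcommand{\Ch}{{\mathcal X}}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}
\title[Degenerating collars and Goldman's conjecture]
{Degenerating collars and Goldman's ergodicity\\ conjecture for small Euler class}
\author{Claude}
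\date{Autonomous unpublished manuscript}

\begin{abstract}
By minimising the harmonic map energy over equivariant maps and degenerating
hyperbolic metrics, we prove Goldman's conjecture that the mapping class group of a
closed surface of genus $\ga\geq 3$ acts ergodically on the component of Euler class
$e$ of the $\mathrm{PSL}_2(\R)$ character variety, for every $e$ with $|e|\leq\ga-1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed oriented surface of genus $\ga\geq2$, let $G=\mathrm{PSL}_2(\R)$
act on the hyperbolic plane $\Hy$, and let $\rho:\pi_1M\to G$ be a representation. A
hyperbolic metric $g$ on $M$ and a $\rho$-equivariant map $u:\widetilde M\to\Hy$ have
harmonic map energy
$$E(u,g)=\frac12\int_M|du|_g^2\,dv_g .$$
The signed area of $u$ is $2\pi e(\rho)$, where the integer $e(\rho)$ is the
\emph{Euler class}. The pair $(u,g)$ is a critical point of $E$ when $u$ is harmonic
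and its Hopf differential vanishes, which for this target means that $u$ is
holomorphic or antiholomorphic. If $u$ is not constant, it then pulls back the metric
of $\Hy$ to a \emph{branched hyperbolic structure} with holonomy $\rho$. This is a
metric of curvature $-1$ with finitely many cone points, whose angles are multiples
of $2\pi$ and whose total branching order is $2\ga-2-|e(\rho)|$.

Goldman \cite{G88} showed that the conjugacy classes of representations fall into
connected components $\Ch_e$, one for each Euler class $|e|\leq2\ga-2$. The two
extreme components are copies of Teichm\"uller space, on which the mapping class
group acts properly. He conjectured \cite{G06} that on each of the others it acts
ergodically, with respect to the natural symplectic measure. Closely related is the
question of Bowditch \cite{Bo} whether a representation that sends every simple closed
curve to a hyperbolic element must be Fuchsian. Both problems concern degeneration of
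the metric $g$, because a collar can pinch at bounded energy only if its core curve
is sent to an element of small translation length.

In this paper we settle Goldman's conjecture for more than half of the components in
every genus $\ga\geq3$. Throughout, simple closed curves are homotopically nontrivial,
and a pair of pants is an embedded one bounded by three such curves.

\begin{thm}\label{thm:main} (Main theorem.)
Suppose that $\rho:\pi_1M\to G$ is faithful, or more generally that it has
non-abelian image on every pair of pants. If $|e(\rho)|\leq\ga-1$, then $\rho$ sends
some simple closed curve to an element that is not hyperbolic.
\end{thm}

\begin{cor}\label{cor:ergodic}
If $|e|\leq\ga-1$ and $(\ga,e)\neq(2,0)$, then the mapping class group of $M$ acts
ergodically on $\Ch_e$.
\end{cor}

Indeed, March\'e and Wolff \cite[Theorem 1.6]{MW} proved for $|e|\leq2\ga-3$ and
$(\ga,e)\neq(2,0)$ that the action is ergodic on the set of classes in $\Ch_e$ that
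send some simple closed curve to a non-hyperbolic element. Faithful representations
are dense \cite{DK}, so the representations killing a given nontrivial element form
an analytic set with empty interior, which is null. Hence almost every representation
is faithful, and by Theorem \ref{thm:main} the set considered in \cite{MW} has full
measure. The case $(\ga,e)=(2,0)$ must be excluded, since ergodicity fails there
\cite{MW}.

Most of the proof works for every Euler class, and gives the following.

\begin{thm}\label{thm:branched}
Suppose that $\rho$ has non-abelian image on every pair of pants and sends every
simple closed curve to a hyperbolic element. Then $\rho$ is the holonomy of a
branched hyperbolic structure on $M$, for one of its two orientations.
\end{thm}

\begin{rmk}
We do not prove the full conjecture. The range $\ga\leq|e|\leq2\ga-3$ is not settled
here, nor is Bowditch's question for the null set of representations that are abelian
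on some pair of pants. The restriction on $e$ enters only through Lemma
\ref{lemma:dimension}.
\end{rmk}

In genus two, Theorem \ref{thm:main} (without the hypothesis on pairs of pants) and
Corollary \ref{cor:ergodic} are due to March\'e and Wolff \cite{MW}, who used trace
reduction. We understand that Souto has an unpublished proof of ergodicity for $e=0$
and $\ga\geq3$, based on harmonic maps. To our knowledge no case with $\ga\geq3$ and
$e\neq0$ was known. For punctured surfaces the analogue of Bowditch's question has a
negative answer \cite{Ya}, and this is one reason why degenerate limits are delicate.

The energy of a representation as a function on Teichm\"uller space was studied in
\cite{GW}. The idea of minimising it to obtain a branched hyperbolic structure, when
no simple closed curve has small translation length, is not ours; see \cite{Th}.
Deroin and Tholozan have announced a general existence result for such structures,
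as reported in \cite{Fa}, which we do not use. The operation of moving branch points
is taken from \cite{Tan,CDF}.

Our starting point is the work of Rupflin and Topping on the Teichm\"uller harmonic
map flow \cite{RT}. Their uniform Poincar\'e estimate \cite{RTP} keeps the Hopf
differential under control as collars pinch, so that the flow splits a map into
branched minimal immersions defined on the components of a nodal surface \cite{RTZ}.
We carry out this splitting for equivariant maps. We do so by direct minimisation,
so the estimate itself is not needed. As in \cite{RTP}, however, we argue by
contradiction, pass to a Deligne--Mumford limit, and spend most of our effort on the
collars.

Suppose that all simple closed curves are hyperbolic. We minimise $E$ over nodal
surfaces carrying limits of the mapping class group orbit of $\rho$ (Lemma
\ref{lemma:minimiser}). A priori the minimising map may be holomorphic on some
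components, antiholomorphic on others, and constant on the rest. The key Lemma
\ref{lemma:key} shows that constant components do not occur, and that a node with
trivial holonomy is the only node of its component. For this we drag the node across
the surface, through other collars if necessary, until it reaches the axis of its own
holonomy, and there we find an elliptic simple closed curve. It then follows that all
components have the same orientation and that the least energy is $2\pi|e|$. The
$2\ga-2-|e|$ branch points can now be moved freely without changing the energy, so a
compact set of minimisers is filled by complex families of that dimension. A version
of Diaz's bound \cite{Di} on complete subvarieties of moduli space, which we prove by
the method of Grushevsky and Krichever \cite{GK}, limits this dimension to $\ga-2$.

\section{Proof of the main result}

We deduce both theorems from the following setting.

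\textit{Assumptions:} The representation $\rho$ sends every simple closed curve to a
hyperbolic element and has non-abelian image on every pair of pants.

Let $\Orb$ be the set of representations obtained from $\rho$ by conjugation and by
orientation preserving mapping classes. They all satisfy the assumptions and have
Euler class $e:=e(\rho)$. We pass to subsequences without comment, and we do not count
the identity as elliptic.

We will use that if $a,b$ are standard generators of a one-holed torus in $M$, then
every $\rho'\in\Orb$ satisfies
\begin{equation}\label{torus}
\kappa:=\tr[\rho'(a),\rho'(b)]\notin[2,18].
\end{equation}
This is due to Goldman \cite{G03}, and we recall the argument. The value $2$ is
excluded since the boundary of the torus is hyperbolic. Suppose $2<\kappa\leq18$. The
traces $x,y,z$ of $a,b,ab$ have modulus greater than $2$ and satisfy
$x^2+y^2+z^2-xyz=\kappa+2$. Hence $xyz>0$, and we may assume $2<x\leq y\leq z$. A
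change of generators replaces $z$ by $z'=xy-z$, and
$$(z-y)(y-z')=(x-2)(y^2-x-2)+\kappa-2\geq\kappa-2 .$$
So $x+y+z$ can be lowered by $2\sqrt{\kappa-2}$ indefinitely, which is absurd.

A \emph{configuration} consists of a possibly empty collection $\si$ of disjoint,
pairwise non-isotopic simple closed curves, a sequence $\rho_n\in\Orb$, and the
following data on each component $Y$ of $M\setminus\si$:
\begin{itemize}
\item a representation $\rho_Y$ of $\pi_1Y$ that is a limit of conjugates of
$\rho_n|_{\pi_1Y}$;
\item a complete hyperbolic metric $g_Y$ of finite area, and a $\rho_Y$-equivariant
$H^1_{loc}$ map $u_Y:\widetilde Y\to\Hy$ of finite energy.
\end{itemize}
We call $Y$ a \emph{piece}. The energy of the configuration is $\sum_YE(u_Y,g_Y)$. Its
infimum over all configurations is denoted $E_*$, and a configuration attaining it is
a \emph{minimiser}.

Since $\rho_Y$ is a limit of representations in $\Orb$, it sends no simple closed
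curve to an elliptic element. Since $u_Y$ has finite energy, loops around punctures
have translation length zero. Each puncture is therefore \emph{parabolic} or
\emph{trivial}, according to its image under $\rho_Y$. A curve of $\si$ is
\emph{regular} if the punctures on both of its sides are parabolic.

\begin{lemma}\label{lemma:minimiser}
(i) Consider a sequence of configurations of bounded energy. After applying mapping
classes, a subsequence has a common multicurve $\si$, and its metrics converge smoothly
locally, away from a multicurve $\si'\supset\si$, to those of a configuration with
multicurve $\si'$. The energy on each component of $M\setminus\si$ is lower
semicontinuous. In particular minimisers exist.

(ii) Each piece $Y$ of a minimiser is of one of two kinds.
\begin{itemize}
\item \emph{Null:} $u_Y$ is constant, $\rho_Y$ is trivial and $Y$ is planar.
\item \emph{Active:} $u_Y$ is a nonconstant holomorphic or antiholomorphic map; we
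call this alternative the orientation of $Y$. The map extends across the trivial
punctures, and defines a branched hyperbolic metric with a cusp at each parabolic
puncture. If $k_Y$ is its total branching order plus the number of trivial punctures,
then
\begin{equation}\label{area}
E(u_Y,g_Y)=2\pi\big(|\chi(Y)|-k_Y\big).
\end{equation}
\end{itemize}
\end{lemma}

The central point of the paper is that minimisers cannot collapse.

\begin{lemma}\label{lemma:key}
In every minimiser, all pieces are active, and a trivial puncture is always the only
puncture of its piece.
\end{lemma}

The next two lemmas remove the remaining trivial punctures and reassemble the surface.

\begin{lemma}\label{lemma:leaf}
Suppose that an active piece of a minimiser has exactly one puncture, and that it is
trivial. Then there is a minimiser with the same multicurve and the same other pieces,
in which this piece has the same orientation and a parabolic puncture.
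\end{lemma}

\begin{lemma}\label{lemma:glue}
In a minimiser, the pieces on the two sides of a regular curve have the same
orientation. If all pieces are active and all curves are regular, then $\rho$ is the
holonomy of a branched hyperbolic structure of that orientation, and $E_*=2\pi|e|$.
\end{lemma}

Finally we need to bound the dimension of families inside a compact part of moduli
space.

\begin{lemma}\label{lemma:dimension}
Let $K$ be a nonempty compact subset of the moduli space of hyperbolic surfaces of
genus $h$ with $m$ punctures. Suppose that each point of $K$ is represented by the
centre of a holomorphic map, with discrete fibres, from a ball in $\C^k$ to
Teichm\"uller space, whose image projects into $K$. Then $k\leq h-2$ if $m=0$, and
$k\leq\max(h-1,0)$ if $m\geq1$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:branched}]
Lemmas \ref{lemma:minimiser}--\ref{lemma:glue} give Theorem \ref{thm:branched}. They
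also show that $E_*=2\pi|e|>0$ and that every piece of every minimiser has the
orientation given by the sign of $e$. We may assume $e>0$, and must prove that
$e\geq\ga$.

Choose a minimiser whose multicurve $\si$ has as many curves as possible. By
\eqref{area},
\begin{equation}\label{count}
\sum_Yk_Y=2\ga-2-e .
\end{equation}
Fix a piece $Y$, of genus $h_Y$. Let $K$ be the set of conformal structures on $Y$
that occur in minimisers with multicurve $\si$ and with the same value of $k_Y$. This
set is compact by Lemma \ref{lemma:minimiser}(i). Indeed, no further curve can pinch,
and since the total energy is always $E_*$, the energy of each piece converges.

Given a point of $K$, we deform it as follows. Near a branch point of order $j$ the
map $u_Y$ is $z\mapsto z^{j+1}$, in a suitable coordinate and in the disc model of
$\Hy$. For a polynomial $P=z^{j+1}+p_{j-1}z^{j-1}+\dots+p_0$ with small coefficients,
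replace the disc $\{|z^{j+1}|<r\}$ by $\{|P|<r\}$, glued in so that the two maps agree
along the boundary. Do this at every branch point, and let the trivial punctures move
freely. We obtain a holomorphic family with $k_Y$ parameters. Neither $\rho_Y$ nor the
area changes, so the family lies in $K$.

Its map to Teichm\"uller space has discrete fibres. For if $u$ and $v$ are two of these
maps on the same marked Riemann surface, then $\cosh\dist(u,v)$ is bounded and
subharmonic, and hence constant. It is strictly subharmonic wherever $u\neq v$ and
$du\neq0$, so $u=v$. The polynomials $P$ then have prescribed critical values, which
leaves only finitely many possibilities.

Lemma \ref{lemma:dimension} now applies with $k=k_Y$. If $\si$ is empty it gives
$k_M\leq\ga-2$. Otherwise it gives $\sum k_Y\leq\sum\max(h_Y-1,0)$. This is again at most
$\ga-2$, because $\sum h_Y\leq\ga$ and no single piece has genus $\ga$. By
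\eqref{count}, $e\geq\ga$.
\end{proof}

It remains to prove the five lemmas.

\begin{proof}[Proof of Lemma \ref{lemma:minimiser}]
(i) There are finitely many multicurves up to homeomorphism, so we may fix $\si$.
Deligne--Mumford compactness \cite{Hu}, applied to each piece, gives $\si'$ and the
convergence of the metrics. Let $Y$ be a component of $M\setminus\si'$. By the
Poincar\'e inequality, after composing with isometries of $\Hy$, the distance of the
maps from a fixed point is bounded in $L^2_{loc}(\widetilde Y)$. Equivariance then
bounds the holonomy of each element of $\pi_1Y$. So the holonomies subconverge, and
the maps subconverge in $L^2_{loc}$ to an equivariant map, with lower semicontinuous
energy \cite{KS}. A diagonal argument provides the sequence $\rho_n$.

(ii) Compactly supported variations of the map and of the conformal structure show
that $u_Y$ is harmonic with vanishing Hopf differential. It is therefore holomorphic
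or antiholomorphic. If it is constant, then $\rho_Y$ fixes a point. As $\pi_1Y$ is
generated by simple loops, none of which is elliptic, $\rho_Y$ is trivial. By
\eqref{torus}, $Y$ is planar.

Now let $u_Y$ be nonconstant and, say, holomorphic. At a trivial puncture it is a
bounded function in the disc model, so it extends. At a parabolic puncture, use upper
half-plane coordinates in which $u_Y(z+1)=u_Y(z)\pm1$. Then $e^{2\pi iu_Y}$ is a
bounded function on a punctured disc with winding number $\pm1$. So the sign is $+$,
the function has a simple zero, and the pulled back metric is a standard cusp. Energy
equals area, and \eqref{area} is the Gauss--Bonnet formula.
\end{proof}

We now fix notation for elements of small translation length. We use the upper
half-plane, with base point $o=i$. A non-elliptic $A\in G$ is represented by a matrix
$(a_{jk})$ of trace at least $2$, and $\tau(A)$ denotes its translation length. Set
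$$\de_A(z)=2\sinh\tfrac12\dist(z,Az),\qquad
f_A(z)=\frac{a_{21}|z|^2+(a_{22}-a_{11})\Rea z-a_{12}}{\Ima z}.$$
Both functions are equivariant under conjugation, and $f_{A^{-1}}=-f_A$. When $\de_A(o)$
is small it is comparable to $|A-I|$. If $A$ is hyperbolic and $r$ is the suitably
signed distance from its axis, then
\begin{equation}\label{displacement}
\de_A=2\sinh(\tau(A)/2)\cosh r,\qquad f_A=2\sinh(\tau(A)/2)\sinh r .
\end{equation}
The level curves of $f_A$ are then called \emph{hypercycles}. If $A$ is parabolic, then
$f_A$ has constant sign, which we call the sign of $A$. By the preceding proof, the
sign of a parabolic puncture of an active piece, with its boundary orientation, is
determined by the orientation of the piece and reverses with it.

In a configuration, we write $A_n=\rho_n(a)$, $B_n=\rho_n(b)$ and so on for loops
$a,b,\dots$, and we name a puncture after a loop around it. The \emph{centre} of a piece
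is the point, depending on $n$, that its normalising conjugation moves to $o$. When
working on a single piece we assume that its centre is $o$.

Let $c$ be a curve of $\si$. Composing $\rho_n$ with the $m$-th power of the Dehn twist
along $c$ preserves its restriction to each piece up to conjugation, and moves the
centre on one side by $C_n^m$. If the puncture on that side is parabolic, then
$\de_{C_n}$ is bounded at the centre. So \emph{twisting} can move the centre to within a
bounded distance of any point on its own hypercycle.

\begin{proof}[Proof of Lemma \ref{lemma:glue}]
Let $c$ be regular, and suppose that the adjacent pieces $Y,Y'$ have opposite
orientations. In particular they are distinct. They induce opposite boundary
orientations on $c$, so $f_{C_n}$ has nonzero limits of the same sign at the two
centres. By \eqref{displacement}, the two hypercycles are a bounded distance apart.
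After twisting, so are the centres, and then the restrictions of $\rho_n$ to
$\pi_1(Y\cup_cY')$ subconverge. In the limit, the two cusps are mapped onto the same
horoball. Remove from each the part beyond one deep horocycle, and glue the two
boundaries by matching their images. This gives a conformal structure on $Y\cup_cY'$
and an equivariant Lipschitz map whose energy is its unsigned area. That area is
strictly smaller than before, contradicting minimality.

The orientations therefore agree, which means that
\begin{equation}\label{opposite}
\text{for regular $c$, the two centres lie on opposite sides of the axis of $C_n$.}
\end{equation}

Now suppose that all pieces are active and all curves are regular. Cut off each cusp
along a short geodesic loop. Triangulate what remains by geodesic triangles, with each
loop as an edge and all branch points among the vertices. Keep the image of one lift
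of each vertex fixed, and extend equivariantly with respect to $\rho_n$. For large $n$
all triangles remain nondegenerate and keep their orientation.

Each boundary loop now develops to a $C_n$-invariant polygon lying on one side of the
axis of $C_n$. By \eqref{opposite}, the two polygons belonging to a curve $c$ lie on
opposite sides, and we insert the annulus between them. The result is a branched
hyperbolic structure with holonomy $\rho_n$. Its cone angles are multiples of $2\pi$
and converge to the original ones, so they eventually equal them. By Gauss--Bonnet its
area is $E_*$, and this area is also $2\pi|e|$. A change of marking turns $\rho_n$ into
a conjugate of $\rho$.
\end{proof}

For Lemmas \ref{lemma:key} and \ref{lemma:leaf} we need two more tools. Let $Y$ be an
active piece of a minimiser, and put $\Gamma=\rho_Y(\pi_1Y)$. The branched metric is
complete, so geodesic rays in $\Hy$ can be lifted, and $u_Y$ is onto once the trivial
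punctures are filled in. Thus $\Hy$ is covered by a bounded neighbourhood of the orbit
$\Gamma o$ together with the horoballs onto which the cusps are mapped. The boundaries
of these horoballs lie in the same neighbourhood. It follows that for each
$\xi\in\partial\Hy$:
\begin{equation}\label{dichotomy}
\begin{gathered}
\text{either $\Gamma o$ meets every horoball based at $\xi$,}\\
\text{or $\xi$ is fixed by a conjugate of a parabolic puncture.}
\end{gathered}
\end{equation}
In particular $\Gamma o$ accumulates at every point of $\partial\Hy$.

Next let $c$ be a trivial puncture of $Y$, and let $\bar Y$ be $Y$ with $c$ filled in.
Dragging the puncture around a loop of $\bar Y$ that avoids the base point defines a
mapping class supported in $Y$. Its action on $\pi_1Y$ induces the identity on
$\pi_1\bar Y$, and conjugates each other peripheral loop by an element of the normal
closure of $c$. It sends $c$ to $w^{-1}cw$, where the class of $w$ in $\pi_1\bar Y$ can
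be prescribed. We call precomposition with this mapping class \emph{pushing $c$ by $w$}.

Fix $w$, and consider a representation near $\rho_Y$ that sends $c,w$ to $C,W$, with
$s=\de_C(o)$ small. By the description above, a push has three effects:
\begin{itemize}
\item it changes the representation by $O(s)$;
\item it conjugates the other peripheral elements by matrices $I+O(s)$;
\item it replaces $\de_C(o)$ and $f_C(o)$ by $\de_C(Wo)$ and $f_C(Wo)$.
\end{itemize}

We call $c$ \emph{balanced} if the axis of $C_n$ stays within a bounded distance of the
centre. The next lemma says that a balanced puncture can be opened up into a cusp of
either sign.

\begin{lemma}\label{lemma:balanced}
Let $c$ be a balanced trivial puncture of an active piece $Y$ of a minimiser.

(i) By pushing $c$, we can modify the sequence $\rho_n$ so that its restrictions to $Y$
converge to a representation arbitrarily close to $\rho_Y$, which sends $c$ to a
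parabolic element of any prescribed sign.

(ii) The piece $Y$ has no other puncture.
\end{lemma}

\begin{proof}
(i) For each $\xi\in\partial\Hy$, the Busemann function of $\xi$ is unbounded above on
$\Gamma o$. By compactness of $\partial\Hy$ there are therefore a finite set
$F\subset\pi_1Y$ and a number $r_0\geq1$ with the following property, for every
representation near $\rho_Y$. If a geodesic is at distance $r\geq r_0$ from $o$, then
for some $w\in F$ the point $Wo$ lies on the same side of it, at distance at least
$r+1$.

Since $c$ is balanced and $\Gamma o$ accumulates everywhere, one push by a fixed element
places $o$ at distance more than $r_0+1$ from the axis of $C_n$, on whichever side we
like. This does not change the limit $\rho_Y$.

Fix a small $\eta>0$. For each large $n$, push repeatedly by elements of $F$ chosen as
above, and stop when $\de_{C_n}(o)$ first exceeds $\eta$. By \eqref{displacement}, each
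push multiplies $\de_{C_n}(o)$ by a factor between $2$ and a constant, and preserves the
sign of $f_{C_n}(o)$. The total change in the representation is a geometric sum of size
$O(\eta)$, so we remain near $\rho_Y$ throughout. The translation length of $C_n$ is
unchanged and tends to zero. The limit of $C_n$ is thus a parabolic element
$I+O(\eta)$ of the chosen sign.

(ii) Suppose there is another puncture $b$, with loops chosen so that $bc$ is simple.
If $b$ is trivial, we first arrange that $o$ is at distance more than $r_0+1$ from the
axis of $B_n$, pushing $b$ once if necessary. Whether or not $b$ is trivial, we may
then assume that $f_{B_n}(o)$ has a fixed sign.

Apply the procedure in (i) to $c$, with this sign. It conjugates $B_n$ by $I+O(\eta)$,
so $o$ stays on the same side of the axis of $B_n$, at distance at least $r_0$. If $b$
is trivial, apply the repeated pushes to $b$ as well. In the limit, $b$ and $c$ are sent
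to parabolic elements $B,C$ of the same sign, with $B$ bounded and $C=I+O(\eta)$.

We may assume that their fixed points differ. For there is a finite subset of $\Gamma$
with no common fixed point in $\partial\Hy$. Pushing $c$ by one of its elements moves
the fixed point of $C$ by a definite amount, and that of $B$ only by $O(\eta)$. So $B$
and $C$ are simultaneously conjugate to
$$\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-y&1\end{pmatrix},
\qquad xy>0,$$
and $\tr BC=2-xy$. As also $\tr BC=2+O(\eta)$, the element $BC$ is elliptic. This is
impossible for a simple closed curve in a limit of elements of $\Orb$.
\end{proof}

The main step is to make a trivial puncture balanced. Its axis may be arbitrarily far
away, and the route to it may lead through other collars.

\begin{lemma}\label{lemma:travel}
Let $c$ be a trivial puncture of an active piece $Y$ of a minimiser.

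(i) If $c$ is the only puncture of $Y$, then the sequence $\rho_n$ can be changed so
that $c$ is balanced, without changing any $\rho_{Y'}$, $g_{Y'}$ or $u_{Y'}$.

(ii) Suppose that $Y$ has another puncture, and that $\tau(C_n)\geq\tau(B_n)$ for every
curve $b$ of $\si$ that is not regular. Then some minimiser has an active piece with a
balanced trivial puncture and at least one other puncture.
\end{lemma}

\begin{proof}
We treat both parts together. Fill in $c$, and let $Z_1,\dots,Z_l$ be the active pieces
that can be reached from $Y$ by crossing regular curves, including $Y$ itself. In
part (i) there is only one. In part (ii) each $Z_j$ has a puncture. Putting the
puncture $c$ on $Z_j$ gives a multicurve $\si_j$ on $M$, whose curves correspond to
those of $\si$. Fix generators for the fundamental groups of all the pieces involved.

A \emph{placement} at stage $n$ consists of an index $j$, a representation
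$\rho'\in\Orb$, and a choice of conjugate of the restriction of $\rho'$ to each of the
pieces of $\si_j$ coming from $Z_1,\dots,Z_l$. We require that $\rho'$ is conjugate to
$\rho_n$ on the remaining pieces, and that it gives the non-regular curves the same
translation lengths as $\rho_n$. The \emph{size} $s$ of the placement is the value of
$\de_{\rho'(c)}(o)$. Its \emph{error} is the sum of the distances of the images of the
generators from their images under the limit representations of the $Z_j$. A sequence
of placements with fixed $j$, whose size and error tend to zero, defines a minimiser
with the same maps as before.

Let $\eps_n\to0$ be the value of $\text{error}+\sqrt s$ for $\rho_n$ itself. Among
placements with
\begin{equation}\label{budget}
\text{error}+\sqrt s\leq\eps_n
\end{equation}
the infimum of $s$ is positive, since $s\geq\tau(C_n)$. Choose one whose size $s_n$ is
less than twice the infimum. We rename the resulting sequence $\rho_n$, and the piece
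containing $c$ we rename $Y$. We claim that $c$ is now balanced.

Suppose instead that the distance from $o$ to the axis of $C_n$ tends to infinity. We
will find placements of size at most $s_n/4$ whose error is larger by only $O(s_n)$.
These satisfy \eqref{budget} for large $n$, which is a contradiction.

The geodesic segments from $o$ to the axis converge to a ray, with endpoint $\xi$ say.
If the first alternative in \eqref{dichotomy} holds, choose $w$ such that $\rho_Y(w)o$
lies at depth at least $2$ in the horoball at $\xi$ through $o$. By
\eqref{displacement}, pushing by $w$ multiplies the size by at most $e^{-2}+o(1)$, as
required. This proves (i), since in that case $Y$ has no parabolic puncture.

Otherwise, one push by a fixed element arranges that $\xi$ is the fixed point of
$\rho_Y(b)$, where $b$ is a parabolic puncture and $d=bc$ is simple. This push changes
the size by a bounded factor and the error by $O(s_n)$. It therefore suffices to find,
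starting from here, placements of size $o(s_n)$ at a further cost of $O(s_n)$. Let $P$
be the pair of pants bounded by $b,c,d$. The surface $Y'=Y\setminus P$ is a copy of $Y$
with $c$ filled in, on which $d$ takes the place of $b$.

Call the side of the axis of $B_n$ that contains $o$ the \emph{near} side. The near
hypercycle is the hypercycle of $B_n$ through $o$, and the far hypercycle is its mirror
image. The segment from $o$ to the axis of $C_n$ converges to a ray into the cusp $b$.
So it contains points $y_n$ between the near hypercycle and the axis of $B_n$ with
$\dist(o,y_n)\to\infty$. The convex set
$$N_n=\{z:\de_{C_n}(z)\leq\de_{C_n}(y_n)\}$$
contains $y_n$ and the axis of $C_n$, and $\de_{C_n}=o(s_n)$ on $N_n$. The image of
$\pi_1P$ is not abelian, so the axes of $B_n$ and $C_n$ differ. This leaves two cases.

\emph{Case 1: the axis of $C_n$ has an endpoint strictly on the near side.} Then $N_n$
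meets the near hypercycle at a point $x_n$. Seen from either $o$ or $x_n$, the element
$B_n$ is bounded and $C_n$ tends to the identity. So at both points, $f_{D_n}$ has the
same nonzero limit as $f_{B_n}(o)$. Also $\tau(D_n)\to0$. By \eqref{displacement} there
are integers $m_n$ for which $\dist(D_n^{m_n}o,x_n)$ is bounded.

Twist along $d$ so as to keep $\rho_n$ fixed on $\pi_1Y'$ and to replace $C_n$ by
$D_n^{-m_n}C_nD_n^{m_n}$. The new size is $o(s_n)$. Since $\pi_1Y$ is generated by
$\pi_1Y'$ and $c$, the error changes by $O(s_n)$.

\emph{Case 2: the axis of $C_n$ lies in the closed far half-plane.} It then has an
endpoint strictly on the far side, so $N_n$ meets the far hypercycle at a point $x_n$.
Moreover the segment from $o$ to the axis of $C_n$ meets the axis of $B_n$, at distance
$t$ from $o$ say. Evaluating \eqref{displacement} at that point gives
$$2\sinh(\tau(C_n)/2)\leq2e^{-t}s_n,\qquad
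2\sinh(\tau(B_n)/2)\geq e^{-t}\de_{B_n}(o).$$
Hence $\tau(C_n)<\tau(B_n)$ for large $n$, and by hypothesis the curve $b$ is regular.

By \eqref{opposite}, the centre of the piece across $b$ lies within a bounded distance
of the far hypercycle. Twisting along $b$, we bring it within a bounded distance of
$x_n$. Now replace $b$ by $d$ in the multicurve. This detaches $P$, and with it the
puncture $c$, from $Y'$ and attaches it to the piece across $b$ (which may be $Y'$
again). We obtain a placement of size $o(s_n)$. On both pieces concerned, the new
generators agree with the old ones modulo the normal closure of $c$. So the error
changes by $O(s_n)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:leaf}]
Let $c$ be the puncture and $Y$ the piece. By Lemma \ref{lemma:travel}(i) we may assume
that $c$ is balanced. Lemma \ref{lemma:balanced}(i) then gives limits $\rho'_Y$
arbitrarily close to $\rho_Y$ for which $C=\rho_Y'(c)$ is parabolic, with the sign of a
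cusp on a piece oriented like $Y$. We may assume that the fixed point $\xi$ of $C$
converges as $\rho_Y'\to\rho_Y$.

The closed surface $\bar Y$ carries a branched hyperbolic metric. We may place the
puncture at a smooth point $p$, with a lift developing to $x\in\Hy$. Triangulate
$\bar Y$ geodesically, with $p$ and the branch points among the vertices, and with an
edge at $p$ that develops to a segment $[x,y]$ pointing directly away from the limit of
$\xi$. Slit this edge open into a degenerate triangle, whose third side is a loop at
$p$ around the puncture.

Keep the image of one lift of each vertex fixed, and extend equivariantly with respect
to $\rho_Y'$. The original triangles keep their orientation. The degenerate triangle
becomes $(x,Cx,y)$, and along its side $[x,Cx]$ we attach the ideal triangle
$(x,Cx,\xi)$ as a cusp. The side $[x,Cx]$ is short and almost orthogonal to $[x,y]$, so
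these two triangles lie on opposite sides of it. By the choice of sign, both are
oriented like the others.

We have built a branched hyperbolic metric on $Y$ with one cusp and holonomy
$\rho'_Y$. Its area is a multiple of $2\pi$ close to $E(u_Y,g_Y)$, and so equals it.
Pushing does not affect the other pieces, so we have the required minimiser.
\end{proof}

Before proving the key lemma we need to locate the null pieces.

\begin{lemma}\label{lemma:null}
Let $W$ be a null piece of a minimiser, and let $c$ be a boundary loop of $W$ for which
$\tau_n:=\tau(C_n)$ is largest. Then the centre of $W$ can be chosen on the axis of
$C_n$, in such a way that $\rho_n$ sends each element of $\pi_1W$ to $I+O(\tau_n)$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_m$ be standard boundary loops of the planar surface $W$, so that their
product is trivial and each $a_ja_k$ with $j<k$ is simple. Choose the centre so that
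$\eps_n=\max_j\de_{\rho_n(a_j)}(o)$ is within a factor $2$ of its infimum over all
centres. Then $\eps_n\to0$, and the limits
$X_j=\lim\eps_n^{-1}\log\rho_n(a_j)$ have sum zero and are not all zero. Simple closed
curves are hyperbolic, so $\tr X_j^2\geq0$ and $\tr(X_j+X_k)^2\geq0$.

Suppose that $\tr X_j^2=0$ for all $j$. Then the numbers $\tr X_jX_k$ are nonnegative
and have sum zero, so they all vanish. The trace form is Lorentzian, so all the $X_j$
are multiples of one nilpotent matrix. Moving the centre a fixed distance towards its
fixed point would divide $\eps_n$ by more than $2$, a contradiction.

Hence $\tr X_j^2>0$ for some $j$, and so $\eps_n=O(\tau_n)$. By \eqref{displacement}, the
axis of $C_n$ passes within a bounded distance of the centre, and we move the centre
onto it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:key}]
Call a minimiser \emph{bad} if it has a null piece, or an active piece with a trivial
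puncture and a further puncture. Suppose that bad minimisers exist. Choose one for
which the sum of $|\chi(Y)|$ over the active pieces is largest and, subject to this,
$\si$ has fewest curves. By Lemma \ref{lemma:leaf} we may assume that no active piece
has a trivial puncture as its only puncture.

Some curve of $\si$ is not regular. Let $c$ be such a curve for which
$\tau_n=\tau(C_n)$ is largest. If one side of $c$ is a trivial puncture of an active
piece, then Lemma \ref{lemma:travel}(ii) contradicts Lemma \ref{lemma:balanced}(ii). So
one side of $c$ is a null piece $W$, and the other is either a null piece or a
parabolic puncture of an active piece. No boundary curve of a null piece is regular,
so Lemma \ref{lemma:null} applies to each null piece adjacent to $c$.

Suppose first that $W$ lies on both sides of $c$, and let $b$ be a loop crossing $c$
once, inside $W\cup c$. The commutator $[c,b]$ is the product of two boundary loops of
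$W$, namely $c$ and $bc^{-1}b^{-1}$. Their matrices of positive trace both tend to $I$.
So $\tr[C_n,B_n]\to2$. As the commutator is hyperbolic, this contradicts \eqref{torus}.

Suppose next that the other side is a different null piece. Both centres lie on the
axis of $C_n$, and after twisting they are within $\tau_n$ of each other. The two pieces
then merge into one null piece. This gives a bad minimiser with the same active pieces
and fewer curves, contrary to our choice.

Suppose finally that the other side is a parabolic puncture of an active piece $Y$.
Normalise so that $C_n$ is diagonal, with entries $e^{\tau_n/2},e^{-\tau_n/2}$, and so
that the centre of $W$ is $o$. For a matrix $A$ put $v(A)=\frac12(a_{11}-a_{22})$. The
standard boundary loops of $W$ have trivial product and matrices $I+O(\tau_n)$, so the
sum of their values of $v$ is $O(\tau_n^2)$. Since $v(C_n)=\sinh(\tau_n/2)$, some other
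boundary loop $a$ has $v(A_n)<0$. Let $d=ca$, and let $P\subset W$ be the pair of pants
bounded by $c,a,d$. Taking the trace of $A_n=C_n^{-1}D_n$ gives
$$v(D_n)\sinh(\tau_n/2)=\cosh(\tau(D_n)/2)\cosh(\tau_n/2)-\cosh(\tau(A_n)/2)>0,$$
because $\tau(A_n)\leq\tau_n$.

If $A_n$ has off-diagonal entries $a_{12},a_{21}$, then the fixed points of $A_n$ and of
$D_n$ are the roots of
$$a_{21}z^2-2v(A_n)z-a_{12}\qquad\text{and}\qquad
e^{-\tau_n/2}a_{21}z^2-2v(D_n)z-e^{\tau_n/2}a_{12}$$
respectively. The entries $a_{12},a_{21}$ are not both zero, since the image of $\pi_1P$
is not abelian. If $a_{21}\neq0$, then the sums of the roots of the two polynomials have
opposite signs. If $a_{21}=0$, then their finite roots have opposite signs. In either
case there is a positive root and a negative root.

So one of $A_n,D_n$ has a fixed point strictly on the same side of the axis of $C_n$ as
the centre of $Y$. Say it is $A_n$, the other case being identical. The connected set
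$\{\de_{A_n}\leq\de_{A_n}(o)\}$ contains $o$ and the axis of $A_n$. It therefore meets the
hypercycle of $C_n$ through the centre of $Y$, at a point where
$\de_{A_n}=O(\tau_n)$. By twisting along $c$ we bring the centre of $Y$ within a bounded
distance of that point.

The restrictions of $\rho_n$ to $\pi_1(Y\cup_cP)$ now converge, with $a$ sent to the
identity. Thus $Y\cup_cP$ is the piece $Y$ with one extra trivial puncture, and it
carries the same map $u_Y$. What remains of $W$, if anything, is still null. We have
found a bad minimiser in which the sum of $|\chi|$ over the active pieces has
increased. This last contradiction proves the lemma.
\end{proof}

We finish with the dimension bound. The proof follows \cite{GK}, arranged so as to
apply to a compact set that need not be a subvariety.

\begin{proof}[Proof of Lemma \ref{lemma:dimension}]
We use the following fact, obtained by maximising a strictly plurisubharmonic function.
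A nonempty compact subset of a Stein manifold cannot contain a nonconstant holomorphic
disc centred at each of its points. For $h=0$ the moduli space of surfaces with
labelled punctures is Stein, and so $k=0$.

Let $h\geq1$, and suppose that $k\geq h-1$ if $m=0$, or that $k\geq h$ if $m\geq1$. We
regard a point of $K$ as a closed Riemann surface $\Si$ with marked points
$p_1,\dots,p_m$, allowing all labellings. Let $\hat K$ be the compact space of such
surfaces together with two points $p,q\in\Si$, where $q$ is arbitrary, and $p$ is
arbitrary if $m=0$ and equal to $p_1$ otherwise. Each point of $\hat K$ is the centre
of a holomorphic family in $\hat K$ of dimension at least $h+1$.

For $p\neq q$, let $\omega$ be the unique meromorphic differential on $\Si$ with simple
poles of residues $1,-1$ at $p,q$, no other poles, and purely imaginary periods. The
function $H=\Rea\int\omega$ is single valued. With $z_1,\dots,z_{2h}$ denoting the zeros
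of $\omega$, repeated according to multiplicity, set
$$\Xi=\sum_{i<j}\big(H(z_i)-H(z_j)\big)^2 .$$
This is continuous where $p\neq q$. As $p$ and $q$ come together,
$\omega/\dist(p,q)$ subconverges to a differential with one double pole. The limit has
$2h$ zeros away from the pole, so the $z_j$ stay away from $p$ and $q$, and $\Xi\to0$.
Thus $\Xi$ attains its supremum on $\hat K$ at a point with $p\neq q$.

Consider the family centred at any such maximum point. Choose a symplectic homology
basis, represented by cycles avoiding $p,q$. On nearby surfaces take the differential
with the same residues and the same $A$-periods as $\omega$. It varies holomorphically.
Requiring its $B$-periods also to stay constant imposes $h$ holomorphic equations, so
they are constant along some nonconstant holomorphic disc through the centre. Along
this disc the periods remain imaginary, so the differential is $\omega$.

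After a branched cover of the disc, the zeros $z_j$ are holomorphic sections, and the
relative periods $\lambda_{ij}=\int_{z_i}^{z_j}\omega$ are holomorphic functions. Then
$\Xi=\sum(\Rea\lambda_{ij})^2$ has Laplacian $2\sum|\lambda'_{ij}|^2$ and an interior
maximum. Hence all $\lambda_{ij}$ are constant. Away from a discrete set, the zeros have
constant multiplicities. Absolute and relative periods are local coordinates on each
stratum of meromorphic differentials \cite{BCGGM}, so $(\Si,p,q)$ is constant along
the disc.

If $m\leq1$, this contradicts the discreteness of the fibres. If $m\geq2$, it shows that
$(p_2,\dots,p_m)$ moves nontrivially while $(\Si,p,q)$ stays fixed. In that case fix a
maximising triple $(\Si,p,q)$. The tuples $(p_2,\dots,p_m)$ that complete it to a point
of $\hat K$ form a compact subset of the Stein manifold $(\Si\setminus\{p\})^{m-1}$.
Each of them gives a maximum point of $\Xi$, and so is the centre of a nonconstant
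holomorphic disc in that subset. This contradicts the fact stated at the start of the
proof.
\end{proof}

\end{document}
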